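\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Pk}{\mathbb{P}^k}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newtheorem*{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Geometric limits and rigidity]{Geometric limits and topology of
endomorphisms of projective spaces: Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study topological conjugacies between holomorphic endomorphisms of
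$\Pk$. In dimension one, structurally stable maps are dense, so a typical
map is topologically conjugate to all of its neighbors.

In higher dimension the opposite can happen robustly. For every $k\ge2$
and $d\ge2$ we construct a nonempty open set of endomorphisms of degree
$d$ such that every topological conjugacy from one of them to any
holomorphic map is holomorphic or antiholomorphic. As in Inou's proof of
the discontinuity of straightening maps, the reason is that a conjugacy
must also respect geometric limits.
\end{abstract}

\maketitle

\section{Introduction}

Let $\End_d(\Pk)$ be the space of holomorphic self-maps of $\Pk$ of
algebraic degree $d\ge2$. For $k=1$, the topological type of a map says
little about its holomorphic type. By the work of Ma\~n\'e, Sad and
Sullivan \cite{MSS} and of McMullen and Sullivan \cite{McS}, there is an
open and dense set of rational maps each of which is conjugate, on the
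whole sphere, to all nearby maps.

For $k\ge2$, stability is no longer dense. Buzzard \cite{Buz} found open
sets of maps with persistent homoclinic tangencies. Berteloot, Bianchi and
Dupont \cite{BBD} developed a theory of stability on the Julia set, which
was extended to arbitrary families in \cite{BJX}. The associated
bifurcation locus has interior points \cite{BT,Duj,Taf}. Gauthier, Taflin
and Vigny \cite{GTV} went further and found an open set in which every
stable analytic subfamily is isotrivial.

These results obstruct deformations, but they do not tell whether two given
maps are conjugate. This leaves the rigidity problem: \emph{is there an
open set of endomorphisms whose topological type determines their
holomorphic type?} It is the counterpart for endomorphisms of the rigidity
of polynomial foliations discovered by Ilyashenko \cite{Ily} (see also
\cite{LR}). We do not know a printed source for the problem in this form,
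and to our knowledge no such open set was known in any dimension or degree.

In this paper, we solve the problem in all dimensions and degrees.

\begin{mthm}
Let $k\ge2$ and $d\ge2$. There exists a nonempty open set
$\Omega\subset\End_d(\Pk)$ with the following property.

Let $f\in\Omega$, let $g$ be a holomorphic self-map of a complex manifold
$X$, and let $h:\Pk\to X$ be a homeomorphism such that
$h\circ f=g\circ h$. Then $h$ is holomorphic or antiholomorphic.
\end{mthm}

We call a map $f$ with this property \emph{topologically rigid}. We do not
assume that $g$ is close to $f$, that $h$ is close to the identity, or that
$h$ has any regularity beyond continuity. The conclusion holds for every
map of $\Omega$, not only for generic ones.

Let $\bar f$ be the map obtained from $f$ by conjugating its coefficients.

\begin{cor}\label{cor-main}
Let $d\ge2$.
\begin{enumerate}
\item For $k\ge2$ and $f\in\Omega$, an endomorphism of $\Pk$ is
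topologically conjugate to $f$ if and only if it is conjugate to $f$ or to
$\bar f$ by a projective automorphism.
\item The set of topologically rigid maps in $\End_d(\Pk)$ has nonempty
interior if and only if $k\ge2$.
\end{enumerate}
\end{cor}

Not every endomorphism is rigid. Indeed, $\Pk$ is the $k$-th symmetric
power of $\mathbb{P}^1$, and every topological conjugacy between rational
maps induces one between their symmetric powers.

Our starting point is Inou's proof that straightening maps are
discontinuous \cite[Section~5]{Inou}. There, a limit of hybrid conjugacies
is only quasiconformal, and yet it carries a Lavaurs map to a Lavaurs map,
so it intertwines two \emph{holomorphic} geometric limits. If straightening
is continuous, this extra relation forces multipliers to agree. One then
gets a local analytic conjugacy, and finally a global algebraic relation.

We follow the same route with a different geometric limit. In higher
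dimension, the inverse branches of a \emph{single} map can converge to a
non-constant map near the Julia set, because contraction along a repeller
can be compensated by expansion near a saddle. Such limits take the place
of Lavaurs maps. They exist robustly, and they are rich enough to make the
conjugacy itself holomorphic.

Several other ideas come from earlier work. Topological invariants produced
by orbits passing near a saddle connection go back to Palis \cite{Pal}.
Astorg and Boc Thaler \cite{ABT} obtained topological invariants of
parabolic skew products from Lavaurs maps. For non-invertible Anosov maps,
An, Gan, Gu and Shi \cite{AGGS} showed that a conjugacy can be
automatically smooth along stable manifolds. Our matched functions are
modeled on those of Gogolev and Rodriguez Hertz \cite{GRH}, and
Theorem~\ref{thm-web} is a variant of Nakai's rigidity theorem for webs
\cite{Nak}. Blenders are due to Bonatti and D\'\i az \cite{BDz}. The one we
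use is of the kind introduced by Dujardin \cite{Duj}, and a saddle whose
unstable manifold crosses a blender is also the basic configuration of
\cite{GTV}. We give complete proofs of the statements we need.

We use the conjugacy outside the Julia set, whereas \cite{GTV} concerns the
Julia set alone. So our result does not contain theirs, and we do not know
the answer to the following.

\begin{question}
Does topological rigidity hold in the following situations?
\begin{enumerate}
\item On an open set, for conjugacies defined only on the Julia set.
\item For generic maps in the interior of the bifurcation locus.
\item On an open set of hyperbolic maps.
\end{enumerate}
\end{question}

The proof of Main Theorem has three steps. First we show that a geometric
limit of rank one gives a holomorphic foliation whose image under any
conjugacy is again holomorphic (Section~\ref{sec-limit}).

Secondly, we move this foliation by the dynamics near a fixed point. We get
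a web which only holomorphic and antiholomorphic maps can respect, and
hence a criterion for rigidity (Theorem~\ref{thm-criterion}).

Thirdly, we construct geometric limits by an argument that is stable under
perturbation (Section~\ref{sec-blender}), and we check the criterion near
an explicit skew product (Section~\ref{sec-skew}).

The main difficulty is that nothing is known about the dynamics of $g$. We
never need to locate saddles or repellers of $g$, because we only use that
limits of its inverse branches are holomorphic. In the last section we
treat polynomial maps and conjugacies defined only on $\C^k$.

\section{Endomorphisms of projective spaces}

In this section, we recall some properties of Julia sets and reduce
rigidity to a local statement.

We use two facts of complex analysis without comment. An injective
holomorphic map between manifolds of the same dimension is biholomorphic
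onto an open set. A continuous map which is holomorphic outside a proper
analytic subset is holomorphic.

\begin{defn}[Julia set]
The \emph{Julia set} $J(f)$ of $f\in\End_d(\Pk)$ is the support of its
equilibrium measure $\mu_f$.
\end{defn}

The following properties are standard. See \cite{DS} for all of them,
\cite[Section~2]{BBD} for (ii), and \cite{BrD} for (iii).

\begin{thm}\label{thm-julia}
Let $f\in\End_d(\Pk)$.
\begin{enumerate}
\item $J(f)$ is nonempty and compact, and $f^{-1}(J(f))=J(f)$. If $f$ is a
polynomial map of $\C^k$, then $J(f)\subset\C^k$.
\item An open set which meets $J(f)$ also meets $J(f')$ for all $f'$ close
to $f$.
\item There is a proper algebraic set $\mathcal{E}\subset\Pk$ such that
$d^{-kn}(f^n)^*\delta_a\to\mu_f$ for all $a\notin\mathcal{E}$.
\end{enumerate}
\end{thm}

From now on $k\ge2$. A \emph{conjugacy} for $f$ is a homeomorphism
$h:\Pk\to X$ onto a complex manifold such that $g=h\circ f\circ h^{-1}$ is
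holomorphic. By invariance of domain, $\dim X=k$.

\begin{lem}\label{lem-global}
If a conjugacy $h$ is holomorphic (resp.\ antiholomorphic) on an open set
$V$ which meets $J(f)$, then it is so on $\Pk$.
\end{lem}

\begin{proof}
Replacing the complex structure of $X$ by its conjugate keeps $g$
holomorphic, so we may assume that $h$ is holomorphic on $V$.

The set $f^n(V)$ is open. Near a point of it which is not a critical value
of $f^n$, we have $h=g^n\circ h\circ\sigma$, where $\sigma$ is a local
inverse of $f^n$ with values in $V$. The critical values form a proper
algebraic set, so $h$ is holomorphic on $f^n(V)$. By
Theorem~\ref{thm-julia}~(iii), these sets cover $\Pk\setminus\mathcal{E}$.
Hence $h$ is holomorphic everywhere.
\end{proof}

\section{Geometric limits}\label{sec-limit}

Here we introduce the maps that replace Lavaurs maps.

\begin{defn}[Geometric limit]
Let $V\subset\Pk$ be open. An \emph{inverse branch} of $f$ on $V$ is a
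holomorphic map $\sigma:V\to\Pk$ such that $f^n\circ\sigma=\id$ for some
$n\ge1$. A \emph{geometric limit} of $f$ on $V$ is a locally uniform limit
of inverse branches.
\end{defn}

\begin{lem}\label{lem-limit}
If $h$ is a conjugacy and $\psi$ is a geometric limit on $V$, then
$h\circ\psi\circ h^{-1}$ is holomorphic on $h(V)$.
\end{lem}

\begin{proof}
Let $\sigma$ be an inverse branch with $f^n\circ\sigma=\id$. Then
$\sigma(V)$ is open and $f^n$ is injective on it. So $g^n$ is injective on
$h(\sigma(V))$, and its inverse $h\circ\sigma\circ h^{-1}$ is holomorphic.
Since $h$ is uniformly continuous, $h\circ\psi\circ h^{-1}$ is a locally
uniform limit of such maps.
\end{proof}

\begin{defn}[Matched function]
Let $h:V\to\tilde V$ be a homeomorphism between complex manifolds. A
holomorphic submersion $u:V\to\C$ is \emph{matched} by $h$ if there are a
holomorphic function $\tilde u$ on $\tilde V$ and a continuous open map
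$H:u(V)\to\C$ such that
\[
\tilde u\circ h=H\circ u.
\]
\end{defn}

\begin{lem}\label{lem-match}
Let $h$ be a conjugacy and let $\psi$ be a geometric limit of constant rank
one near a point $x$. Then, near $x$, there is a submersion $u$ matched by
$h$ such that $\ker du=\ker D\psi$.
\end{lem}

\begin{proof}
By the rank theorem, $\psi=\iota\circ u$ on a small connected neighborhood
$V$ of $x$, where $u:V\to\C$ is a submersion and $\iota$ is an embedding.
We may assume that $h(\psi(V))$ lies in a chart of $X$. The map
$h\circ\psi\circ h^{-1}$ is holomorphic and non-constant, so one of its
coordinates $\tilde u=\pi\circ h\circ\psi\circ h^{-1}$ is non-constant.
Put $H=\pi\circ h\circ\iota$. Then $\tilde u\circ h=H\circ u$. If
$O\subset u(V)$ is open, then so is $H(O)=\tilde u(h(u^{-1}(O)))$, because
$\tilde u$ is an open map.
\end{proof}

\section{Webs and conjugacies}

The next theorem turns matched functions into regularity. It is the key to
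rigidity.

\begin{defn}[Rigid position]
Holomorphic functions $u_0,\dots,u_{k+1}$ on a $k$-dimensional manifold are
\emph{in rigid position} at $x$ if $du_0,\dots,du_{k-1}$ form a basis at
$x$, and the coefficients in
\[
du_k=\sum_{i=0}^{k-1}a_i\,du_i,\qquad
du_{k+1}=\sum_{i=0}^{k-1}b_i\,du_i
\]
satisfy the following: all $a_i$ are nonzero, and $b_0/a_0$ and $b_1/a_1$
are linearly independent over $\R$.
\end{defn}

This is an open condition on $x$. It implies that $du_{k+1}\ne0$ and that
any $k$ of $du_0,\dots,du_k$ are linearly independent.

\begin{thm}\label{thm-web}
Let $h:V\to\tilde V$ be a homeomorphism between connected complex manifolds
of dimension $k\ge2$. Assume that $u_0,\dots,u_{k+1}$ are in rigid position
at every point of $V$ and are matched by $h$. Then $h$ is holomorphic or
antiholomorphic.
\end{thm}

Write $\tilde u_j\circ h=H_j\circ u_j$. If $I\subset\{0,\dots,k\}$ has $k$
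elements, then $(u_i)_{i\in I}$ is a local biholomorphism. Since the $H_i$
are open, $(\tilde u_i)_{i\in I}$ is an open map. By Sard's theorem its
Jacobian does not vanish identically. Likewise $\tilde u_{k+1}$ is open,
hence non-constant. Let $Z\subset\tilde V$ be the proper analytic subset
where $d\tilde u_{k+1}$ or one of these Jacobians vanishes.

\begin{lem}\label{lem-smooth}
If $h(x)\notin Z$, then $h$ is a real-analytic diffeomorphism near $x$.
\end{lem}

\begin{proof}
After subtracting constants, $u_j(x)=\tilde u_j(h(x))=0$ for all $j$. Use
$(u_0,\dots,u_{k-1})$ and $(\tilde u_0,\dots,\tilde u_{k-1})$ as charts.
Then $h=H_0\times\dots\times H_{k-1}$, and we must show that each $H_i$,
$i<k$, is a real-analytic diffeomorphism near $0$.

Choose $j<k$ with $j\ne i$. Let $U(s,t)$ and $\tilde U(s,t)$ be the
restrictions of $u_k$ and $\tilde u_k$ to the coordinate planes of indices
$(i,j)$. All their first partial derivatives at the origin are nonzero, and
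\begin{equation}\label{eq-plane}
\tilde U(H_i(s),H_j(t))=H_k(U(s,t)).
\end{equation}
For small $s$ and $t$, define $\phi_t(s)$ by $U(\phi_t(s),0)=U(s,t)$.
Define $\tilde\phi_t(s)$ in the same way from $\tilde U$. Applying
\eqref{eq-plane} at $(\phi_t(s),0)$ and at $(s,t)$ gives
\begin{equation}\label{eq-intertwine}
H_i\circ\phi_t=\tilde\phi_{H_j(t)}\circ H_i.
\end{equation}

We have $\phi_t(s)=s+t\,v(s)+O(t^2)$ with $v(0)\neq0$. In the holomorphic
coordinate $\zeta=\int_0^s ds/v$, this reads
$\phi_t(\zeta)=\zeta+t+O(t^2)$. Choose the analogous coordinate for
$\tilde\phi$, and let $K$ be the expression of $H_i$ in these coordinates.
Then \eqref{eq-intertwine} becomes
\begin{equation}\label{eq-step}
K(\phi_t(\zeta))=K(\zeta)+H_j(t)+O(|H_j(t)|^2),
\end{equation}
uniformly for small $\zeta$ and $t$.

Fix small $\zeta$ and $a$, and take $t=a/n$. For $0\le m\le n$ we have
$\phi_t^m(\zeta)=\zeta+ma/n+O(|a|^2/n)$. Summing \eqref{eq-step} along this
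orbit, we obtain
\[
K(\phi_t^n(\zeta))-K(\zeta)=nH_j(a/n)\bigl(1+O(|H_j(a/n)|)\bigr).
\]
Since $H_j(a/n)\to0$ as $n\to\infty$, it follows that
\[
K(\zeta+a)-K(\zeta)=\lim_{n\to\infty}nH_j(a/n).
\]
The right-hand side does not depend on $\zeta$, and $K(0)=0$. So $K$ is
additive near $0$. Being continuous and open, it is an invertible
$\R$-linear map there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-web}]
Let $h(x)\notin Z$ and $A=Dh(x)$. The function $\tilde u_j\circ h$ is
constant on the fibers of $u_j$, so
\[
d\tilde u_j\circ A=\alpha_j\,du_j+\beta_j\,\overline{du_j}
\]
for some $\alpha_j,\beta_j\in\C$. Write
$d\tilde u_k=\sum_{i<k}\tilde a_i\,d\tilde u_i$ and
$d\tilde u_{k+1}=\sum_{i<k}\tilde b_i\,d\tilde u_i$ at $h(x)$. All
$\tilde a_i$ are nonzero. Comparing the coefficients of $du_i$ and
$\overline{du_i}$ for $i<k$, we get
\[
\tilde a_i\alpha_i=\alpha_ka_i,\qquad
\tilde a_i\beta_i=\beta_k\bar a_i,\qquad
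\tilde b_i\alpha_i=\alpha_{k+1}b_i,\qquad
\tilde b_i\beta_i=\beta_{k+1}\bar b_i.
\]

Suppose that $\alpha_k\beta_k\ne0$. Then $\alpha_i\beta_i\neq0$ for $i<k$,
and
\[
\frac{\alpha_{k+1}}{\alpha_k}\cdot\frac{b_i}{a_i}
=\frac{\tilde b_i}{\tilde a_i}
=\frac{\beta_{k+1}}{\beta_k}\cdot\overline{\Bigl(\frac{b_i}{a_i}\Bigr)}.
\]
Thus the $\R$-linear map
$c\mapsto(\alpha_{k+1}/\alpha_k)c-(\beta_{k+1}/\beta_k)\bar c$ vanishes at
$b_0/a_0$ and at $b_1/a_1$, hence identically. So
$\alpha_{k+1}=\beta_{k+1}=0$. This is impossible, since $A$ is invertible
and $d\tilde u_{k+1}\ne0$.

Therefore either $\beta_k=0$ or $\alpha_k=0$. In the first case all
$\beta_i$ with $i<k$ vanish, and $A$ is $\C$-linear. In the second case $A$
is antilinear. These alternatives are closed and mutually exclusive, and
$\tilde V\setminus Z$ is connected. Hence $h^{-1}$ is holomorphic or
antiholomorphic on $\tilde V\setminus Z$, and then on $\tilde V$. The same
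follows for $h$.
\end{proof}

Now we return to dynamics.

\begin{defn}
We say that $f\in\End_d(\Pk)$ satisfies (C1)--(C3) at a fixed point $r$ if
the following hold, where $L=Df(r)$.
\begin{itemize}
\item[(C1)] We have $r\in J(f)$, all coefficients of the characteristic
polynomial of $L$ are nonzero, and $\tr L\cdot\tr L^{-1}\notin\R$.
\item[(C2)] There is a geometric limit $\psi$ of constant rank one on a
neighborhood of $r$.
\item[(C3)] If $\ell$ is a linear form with $\ker\ell=\ker D\psi(r)$, then
$\ell,\ell L,\dots,\ell L^{k-1}$ are linearly independent.
\end{itemize}
\end{defn}

\begin{thm}\label{thm-criterion}
If $f$ satisfies \textup{(C1)--(C3)} at some fixed point, then $f$ is
topologically rigid.
\end{thm}

\begin{proof}
Let $h$ be a conjugacy. By Lemma~\ref{lem-match}, we have
$\tilde u\circ h=H\circ u$ near $r$, and we may take $\ell=du(r)$. Put
$u_j=u\circ f^j$ for $0\le j\le k+1$. These are submersions near $r$, and
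they are matched by $h$ because
$(\tilde u\circ g^j)\circ h=H\circ u_j$.

We have $du_j(r)=\ell L^j$, so $du_0,\dots,du_{k-1}$ form a basis at $r$ by
(C3). By the Cayley--Hamilton theorem and (C1), $L^k=\sum_{i<k}a_iL^i$ with
all $a_i\ne0$. Here $a_{k-1}=\tr L$ and $a_1/a_0=-\tr L^{-1}$. Multiplying
by $L$, we find $L^{k+1}=\sum_{i<k}b_iL^i$ with $b_0=a_{k-1}a_0$ and
$b_1=a_0+a_{k-1}a_1$. Hence $b_0\neq0$ and
\[
\frac{b_1/a_1}{b_0/a_0}=1+\frac{a_0}{a_1a_{k-1}}
=1-\frac{1}{\tr L\cdot\tr L^{-1}}\notin\R.
\]
So the $u_j$ are in rigid position near $r$. By Theorem~\ref{thm-web}, $h$
is holomorphic or antiholomorphic near $r$. Since $r\in J(f)$,
Lemma~\ref{lem-global} finishes the proof.
\end{proof}

\begin{rem}
No condition on $g$ enters the criterion. Some condition like (C3) cannot
be avoided in this argument. For example, if $\psi$ factors through one
coordinate of a product map, then all the $u_j$ define the same foliation.
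\end{rem}

\section{Blenders}\label{sec-blender}

In this section, we construct geometric limits of rank one. We compose many
contractions, chosen so that the image keeps meeting the unstable manifold
of a saddle. Then we apply the inverse branch at the saddle until the image
has regained a definite size.

Write points of $\C^k$ as $(z,w)\in\C^{k-1}\times\C$, and use the maximum
norm. Let $\D_t=\{|w|<t\}$. Fix numbers $0<T_0<T$, points
$e_0,\dots,e_N\in\C^{k-1}$ of norm at most one, and invertible affine maps
$A_j(w)=\lambda_jw+t_j$, $0\le j\le N$. We assume the following.
\begin{itemize}
\item[(B1)] $|\lambda_0|>1$, and the fixed point $w_0$ of $A_0$ lies in
$\D_{T_0}$.
\item[(B2)] $|\lambda_j|<1$ and $A_j(\overline{\D}_{T+1})\subset\D_T$ for
$1\le j\le N$.
\item[(B3)] $\overline{\D}_{T_0}\subset\bigcup_{j=1}^NA_j(\D_{T_0})$.
\end{itemize}
Let
\[
\B=\{\|z\|<2\}\times\D_T,\qquad \B'=\{\|z\|<3\}\times\D_{T+1}.
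\]

\begin{thm}\label{thm-blender}
There exists $\eta>0$ with the following property. Let
$G_0,\dots,G_N:\B'\to\C^k$ be holomorphic maps such that $G_j$ is
$\eta$-close to $(z,w)\mapsto(e_j,A_j(w))$ in the $C^1$ norm.

Then some sequence of compositions of the $G_j$ is defined on $\B$ and
converges locally uniformly to a map $\psi:\B\to\C^k$ of constant rank one.
At each point, $\ker D\psi$ is the kernel of a form $dw+\sum_i\sigma_i\,dz_i$
with $\sum_i|\sigma_i|\le1$.
\end{thm}

We prove this in the remainder of the section. We take $\eta$ small and put
$\theta=\sqrt\eta$. The constants in $O(\cdot)$ depend only on the data
fixed above. Write $G_j=(G_j^z,G_j^w)$.

We call a linear form \emph{flat} if it equals
$c\,(dw+\sum\sigma_i\,dz_i)$ with $c\ne0$ and $\sum|\sigma_i|\le\theta$. All
entries of $DG_j$ are $O(\eta)$, except for
$\partial_wG_j^w=\lambda_j+O(\eta)$. Therefore:
\begin{equation}\label{eq-flat}
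\text{if $\ell$ is flat, then $\ell\circ DG_j(x)$ is flat for all $x\in\B'$
and $0\le j\le N$.}
\end{equation}

The first lemma gives an equation $\Delta=0$ for the unstable manifold.

\begin{lem}\label{lem-graph}
There is a holomorphic function $\gamma=w_0+O(\eta)$ on $\{\|z\|<3\}$ such
that $\Delta(z,w)=w-\gamma(z)$ satisfies
\[
\Delta\circ G_0=M\cdot\Delta\quad\text{on }\B',
\]
where $M$ is holomorphic and $M=\lambda_0+O(\eta)$.
\end{lem}

\begin{proof}
Write $G_0^w=w_0+\lambda_0(w-w_0)+E$, where $E$ is $\eta$-small in $C^1$.
The graph of $\gamma$ is mapped into itself by $G_0$ if and only if
\[
\gamma(z)=w_0+\lambda_0^{-1}
\bigl(\gamma(G_0^z(z,\gamma(z)))-w_0-E(z,\gamma(z))\bigr).
\]
The right-hand side defines an operator which preserves the set of
holomorphic functions with $|\gamma-w_0|\le\eta/(|\lambda_0|-1)$. By
Cauchy's estimates, such functions have derivative $O(\eta)$ on
$\{\|z\|\le2\}$, where $G_0^z$ takes its values. So the operator has
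Lipschitz constant $|\lambda_0|^{-1}+O(\eta)<1$ in the uniform norm. Let
$\gamma$ be its fixed point.

The function $\Delta\circ G_0$ vanishes on the graph of $\gamma$, and its
$w$-derivative is $\lambda_0+O(\eta)$. Integrating from $\gamma(z)$ to $w$
gives the formula.
\end{proof}

Fix $T_1\in(T_0,T)$ and put $x_1=(0,T_1)\in\B$.

\begin{lem}\label{lem-contract}
There are indices $j_1,j_2,\ldots\in\{1,\dots,N\}$ such that the maps
$\Gamma_m=G_{j_1}\circ\dots\circ G_{j_m}:\B\to\B$ and the functions
$u_m=\Delta\circ\Gamma_m$ satisfy the following.
\begin{enumerate}
\item $0<\sup_\B|u_m|\to0$ as $m\to\infty$.
\item $u_m$ has a zero in $\{0\}\times\D_{T_1}$.
\item $\sup_\B|u_m|=O(|u_m(x_1)|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal{U}$ be the class of holomorphic functions $u$ on $\B$ such
that $du$ is flat everywhere and $\log\partial_wu$ is $\theta$-Lipschitz.
It contains $\Delta$. For $u\in\mathcal{U}$, put $c(u)=\partial_wu(0)$ and
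$b(u)=-u(0)/c(u)$. Integrating $du$ along segments, we get
\begin{equation}\label{eq-affine}
u(z,w)=c(u)\bigl(w-b(u)+O(\theta)\bigr)\quad\text{on }\B.
\end{equation}

Let $u\in\mathcal{U}$ and $j\ge1$. By (B2), $G_j$ maps $\B'$ into $\B$ and
has Lipschitz constant at most some fixed $\lambda_*<1$. The differential
of $u\circ G_j$ is flat by \eqref{eq-flat}. Moreover
\[
\partial_w(u\circ G_j)=(\partial_wu\circ G_j)\cdot\chi,
\]
where $\chi$ is holomorphic on $\B'$ and $\chi=\lambda_j+O(\eta)$. By
Cauchy's estimates, $\log\chi$ is $O(\eta)$-Lipschitz on $\B$. Since
$\lambda_*\theta+O(\eta)\le\theta$, we have $u\circ G_j\in\mathcal{U}$.

If $|b(u)|\le T_0$, the last two displayed formulas give
\[
c(u\circ G_j)=\lambda_j\,c(u)\,(1+O(\theta)),\qquad
b(u\circ G_j)=A_j^{-1}(b(u))+O(\theta).
\]
By (B3) and compactness, there is $\varepsilon>0$ such that every
$b\in\overline{\D}_{T_0}$ satisfies $|A_j^{-1}(b)|\le T_0-\varepsilon$ for
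some $j\ge1$. So we can choose $j$ with $|b(u\circ G_j)|\le T_0$.

Now $b(\Delta)=\gamma(0)\in\D_{T_0}$ by (B1). By induction we obtain
$u_m\in\mathcal{U}$ with $|b(u_m)|\le T_0$ and $c(u_m)\to0$. Then (i) and
(iii) follow from \eqref{eq-affine}, and (ii) follows from
\eqref{eq-affine} and Rouch\'e's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-blender}]
Let $\varepsilon_0=(T-T_0)/(|\lambda_0|+1)$. Take $m$ so large that
$\sup_\B|u_m|<\varepsilon_0$. Put
\[
\psi_{m,i}=G_0^i\circ\Gamma_m,\qquad
s_i=\sup_\B|\Delta\circ\psi_{m,i}|.
\]
Suppose that $\psi_{m,i}(\B)\subset\B$ and $s_i<\varepsilon_0$. Then
$\psi_{m,i+1}$ is defined, and Lemma~\ref{lem-graph} gives
\[
\tfrac12(|\lambda_0|+1)\,s_i\le s_{i+1}\le(|\lambda_0|+1)\,s_i<T-T_0.
\]
Since $|\gamma|<T_0$, it follows that $\psi_{m,i+1}(\B)\subset\B$. As
$s_0>0$, there is a first $n=n(m)$ with $s_n\ge\varepsilon_0$. The $s_i$
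grow geometrically, so $\sum_{i\le n}s_i=O(1)$. Put
$\psi_m=\psi_{m,n}:\B\to\B$ and $v_m=\Delta\circ\psi_m$.

Let $d_i$ be the diameter of $\psi_{m,i}(\B)$. The $z$-projection of
$\psi_{m,i+1}(\B)$ has diameter $O(\eta)d_i$, and $w=\Delta+\gamma(z)$.
Hence $d_{i+1}\le2s_{i+1}+d_i/2$, and so $\sum_{i\le n}d_i=O(1)$. Now
\[
v_m=u_m\prod_{i<n}M\circ\psi_{m,i},
\]
and $\log M$ is $O(\eta)$-Lipschitz on $\B$ by Cauchy's estimates. Thus the
oscillation of $\log|v_m/u_m|$ on $\B$ is bounded independently of $m$.
Since $\sup_\B|v_m|\ge\varepsilon_0$, Lemma~\ref{lem-contract}~(iii) shows
that $|v_m(x_1)|$ is bounded away from zero. By
Lemma~\ref{lem-contract}~(ii), $v_m$ vanishes somewhere on
$\{0\}\times\D_{T_1}$.

By Montel's theorem, a subsequence of $\psi_m$ converges to a map $\psi$.
The function $v=\Delta\circ\psi$ has a zero and $v(x_1)\neq0$, so it is not
constant. Each $dv_m$ is flat by \eqref{eq-flat}, so
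$\sum_i|\partial_{z_i}v|\le\theta|\partial_wv|$. Hence $\partial_wv$ is not
identically zero. By Hurwitz's theorem it vanishes nowhere, and $dv$ is
flat.

Finally, each $DG_j$ is $O(\eta)$-close to a matrix of rank one, so its
second exterior power has norm at most $1/2$. Since $\psi_m$ is a
composition of at least $m$ such maps, the second exterior power of $D\psi$
vanishes. Therefore $\psi$ has rank exactly one, and $\ker D\psi=\ker dv$.
\end{proof}

\section{Perturbation of skew products}\label{sec-skew}

In this section, we prove the following.

\begin{thm}\label{thm-open}
Let $k\ge2$ and $d\ge2$. There is a polynomial map $F\in\End_d(\Pk)$ such
that every $f\in\End_d(\Pk)$ close to $F$ satisfies \textup{(C1)--(C3)} at
some fixed point.
\end{thm}

We look for $F$ in the form
\[
F(z,w)=\bigl(p_1(z_1),\dots,p_{k-1}(z_{k-1}),\,q(z,w)\bigr),
\]
where
\[
p_i(\zeta)=\rho_i(\zeta-\zeta^d),\qquad
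q(z,w)=\delta w^d+\Bigl(\frac{2}{\kappa}(1-z_1)+\frac{z_1}{2}\Bigr)w
+\sum_{i=1}^{k-1}z_i^2 .
\]
Here $\kappa=t\sqrt{-1}$ with $0<t<1$, the number $\delta\ne0$ is small,
and the $\rho_i$ are large. The homogeneous part of degree $d$ of $F$
vanishes only at the origin, so $F\in\End_d(\Pk)$.

The points $0$ and $1$ are simple zeros of $\zeta-\zeta^d$. Let
$\delta\to0$ and $\rho_i\to\infty$ for all $i$. By the implicit function
theorem, $F$ has inverse branches $R$ and $S$, defined on arbitrarily large
polydisks, which converge locally uniformly as follows:
\[
R(z,w)\to\Bigl(0,\frac{\kappa}{2}w\Bigr),\qquad
S(z,w)\to\bigl((1,0,\dots,0),\,2w-2\bigr).
\]
Let $G_0=S$. Let $G_1,\dots,G_4$ be the four compositions of two maps, each
of which is $S\circ R$ or $R\circ S$. These are inverse branches of $F$,
and $G_j$ converges to a map $(e_j,A_j(w))$ with $\|e_j\|\le1$ and $A_j$
affine.

\begin{lem}\label{lem-model}
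For $t$ close to $1$, there is $w_*$ with $|w_*|<1$ such that
\textup{(B1)--(B3)} hold in the coordinate $w-w_*$, with $T_0=4$ and any
sufficiently large $T$.
\end{lem}

\begin{proof}
The second components of $S\circ R$ and $R\circ S$ converge to $\kappa w-2$
and $\kappa w-\kappa$. Put
\[
w_*=-\frac{2+\kappa}{2(1-\kappa)},\qquad c=\frac{2-\kappa}{2}.
\]
In the coordinate $\omega=w-w_*$, these two maps are $\kappa\omega\mp c$.
So $A_1,\dots,A_4$ are the maps $\kappa^2\omega\pm c\pm\kappa c$. Since
$|\kappa|<1$, (B2) holds for large $T$.

Conditions (B1) and (B3) and the inequality $|w_*|<1$ are open, so it
suffices to check them at $t=1$. There $|w_*|^2=5/8$. The map $A_0$ has
derivative $2$ and fixes $w=2$, and $|2-w_*|<3$. This gives (B1).

At $t=1$ the four points $\pm c\pm\kappa c$ are the vertices of a square
centered at $0$, and they have modulus $\sqrt{5/2}$. If $|\omega|\le4$, one
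of them, say $c'$, makes an angle at most $\pi/4$ with $\omega$. Then
\[
|\omega-c'|^2\le|\omega|^2-\sqrt5\,|\omega|+\tfrac52<16 .
\]
This gives (B3).
\end{proof}

Fix such a $t$, and fix such a $T$ with $T>2k$. Let $\B$, $\B'$ and $\eta$
be as in Theorem~\ref{thm-blender}, in the coordinate $w-w_*$. We take
$\delta$ so small and the $\rho_i$ so large that the $G_j$ are defined near
$\overline{\B'}$ and are $\eta/2$-close in $C^1$ to their limits there.

The origin is a repelling fixed point of $F$, with
\[
L=DF(0)=\operatorname{diag}(\rho_1,\dots,\rho_{k-1},2/\kappa).
\]
The elementary symmetric functions of these eigenvalues are nonzero
polynomials in the $\rho_i$. The function $\tr L\cdot\tr L^{-1}$ is
holomorphic and non-constant in the $\rho_i$. So, after a small change of
the $\rho_i$, the eigenvalues are distinct and $L$ satisfies the algebraic
conditions in (C1).

\begin{lem}\label{lem-origin}
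The origin belongs to $J(F)$.
\end{lem}

\begin{proof}
Points of $J(F)$ have bounded orbits, so they satisfy $\|z\|<2$ when the
$\rho_i$ are large. The first component of $R$ depends only on $z$. It
fixes $0$ and maps $\{\|z\|<2\}$ into a compact subset of this polydisk, so
its iterates converge to $0$. Since $J(F)$ is nonempty, compact and
backward invariant, it contains a point of the form $(0,w)$.

On the invariant line $z=0$, the map $F$ is the polynomial
$Q(w)=\delta w^d+(2/\kappa)w$. It is not conjugate to $w^d$, because it has
a non-real multiplier. Hence $Q$ has no exceptional point in $\C$, and the
backward orbit of $w$ accumulates on all of the Julia set of $Q$
\cite[\S4]{Mil}. This set contains the repelling fixed point $0$.
\end{proof}

To get (C3), we use a second preimage of the origin.

\begin{lem}\label{lem-cyclic}
If $\delta$ is small enough, there is a point $r'\in\B$ such that $F(r')=0$,
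the matrix $DF(r')$ is invertible, and the following holds. Whenever
$\max_i|\sigma_i|\le1$, the form
\[
\ell=\Bigl(dw+\sum_i\sigma_i\,dz_i\Bigr)\circ DF(r')^{-1}
\]
is such that $\ell,\ell L,\dots,\ell L^{k-1}$ are linearly independent.
\end{lem}

\begin{proof}
Let $r'=(1,\dots,1,w')$, where $w'$ is the root of
$\delta w^d+w/2+k-1$ which tends to $-2(k-1)$ as $\delta\to0$. Then
$F(r')=0$, and $r'\in\B$ since $T>2k$. At $r'$ we have
$\partial_{z_i}q=2$ for $i\ge2$. As $\delta\to0$,
\[
\partial_wq\to\frac12,\qquad
\partial_{z_1}q\to2-2(k-1)\Bigl(\frac12-\frac2\kappa\Bigr).
\]
The imaginary part of the last number has modulus $4(k-1)/t>4$. So for
small $\delta$ we have $|\partial_{z_i}q|>|\partial_wq|>0$ at $r'$ for
every $i$. Also $p_i'(1)=\rho_i(1-d)\ne0$. Thus $DF(r')$ is invertible, and
\[
\ell=\frac{dw}{\partial_wq}+\sum_i\frac{1}{p_i'(1)}
\Bigl(\sigma_i-\frac{\partial_{z_i}q}{\partial_wq}\Bigr)dz_i .
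\]
All coefficients of $\ell$ are nonzero. Since $L$ is diagonal with distinct
eigenvalues, Vandermonde's determinant gives the conclusion.
\end{proof}

The smallness of $\delta$ required here does not depend on the $\rho_i$, so
all our choices are compatible. We now fix $F$.

\begin{proof}[Proof of Theorem~\ref{thm-open}]
Let $f\in\End_d(\Pk)$ be close to $F$, and let $r_f$ be its repelling fixed
point near the origin. There is a neighborhood $W$ of the origin,
independent of $f$, on which the iterates of the local inverse of $f$
converge to $r_f$. By Lemma~\ref{lem-origin} and
Theorem~\ref{thm-julia}~(ii), $W$ meets $J(f)$. Since $J(f)$ is closed and
backward invariant, $r_f\in J(f)$. The other conditions in (C1) are open,
so (C1) holds at $r_f$.

By the implicit function theorem, $G_0,\dots,G_4$ persist on $\B'$ as
inverse branches of $f$, and they remain $\eta$-close in $C^1$ to the maps
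$(e_j,A_j(w))$. Theorem~\ref{thm-blender} gives a geometric limit $\psi_0$
of $f$ on $\B$ of constant rank one.

Let $r'_f\in\B$ be the preimage of $r_f$ near $r'$, and let $\tau$ be the
local inverse of $f$ with $\tau(r_f)=r'_f$. Then $\psi=\psi_0\circ\tau$ is
a geometric limit of constant rank one near $r_f$. This is (C2).

The kernel of $D\psi(r_f)$ is that of
$(dw+\sum\sigma_i\,dz_i)\circ Df(r'_f)^{-1}$ for some $\sigma$ with
$\max|\sigma_i|\le1$. Such $\sigma$ form a compact set, so the conclusion
of Lemma~\ref{lem-cyclic} holds for all of them when $f$ is close enough to
$F$. This is (C3).
\end{proof}

\section{Rigidity}

We can now put the three steps together.

\begin{proof}[Proof of Main Theorem]
Let $\Omega$ be the neighborhood of $F$ given by Theorem~\ref{thm-open}.
Every $f\in\Omega$ is topologically rigid by Theorem~\ref{thm-criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
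A holomorphic homeomorphism of $\Pk$ is a projective automorphism. An
antiholomorphic one is a projective automorphism composed with complex
conjugation. So (i) follows from Main Theorem, as does the case $k\ge2$ of
(ii).

For $k=1$, every nonempty open set contains a map $f$ which is
topologically conjugate to all nearby maps \cite{MSS,McS}. The M\"obius
conjugacy classes of $f$ and $\bar f$ have dimension three, while
$\End_d(\mathbb{P}^1)$ has dimension $2d+1\ge5$. So $f$ is not
topologically rigid.
\end{proof}

\section{The case of polynomial maps}

Since $F$ is polynomial, $\Omega$ contains a nonempty open subset of the
space of polynomial maps of $\C^k$ of degree $d$ that extend to
endomorphisms of $\Pk$. For these maps, the conjugacy need not be defined
at infinity.

\begin{thm}
Let $f\in\Omega$ be polynomial, and let $g$ be a polynomial map of $\C^k$
which extends to an endomorphism of $\Pk$. If $h$ is a homeomorphism of
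$\C^k$ with $h\circ f=g\circ h$, then $h$ or $\bar h$ is a polynomial
automorphism.
\end{thm}

\begin{proof}
The geometric limit constructed in Section~\ref{sec-skew}, and the inverse
branches converging to it, take their values in a compact subset of $\C^k$.
So the proofs of Theorem~\ref{thm-criterion} and Lemma~\ref{lem-global}
apply with $\C^k$ in place of $\Pk$. After replacing $(h,g)$ by
$(\bar h,\bar g)$ if necessary, $h$ is a holomorphic automorphism of
$\C^k$. Counting preimages shows that $g$ has degree $d$.

The Green function $\mathcal{G}_f=\lim d^{-n}\log^+\|f^n\|$ is continuous
and satisfies $\mathcal{G}_f\circ f=d\,\mathcal{G}_f$, and
$\mathcal{G}_f-\log^+\|\cdot\|$ is bounded \cite{DS}. The same holds for
$g$. Let $C$ be the maximum of $\mathcal{G}_g\circ h$ on the compact set
$\{\mathcal{G}_f\le d\}$. If $\mathcal{G}_f(x)\ge1$, we can write
$x=f^n(y)$ with $n\ge0$ and $1\le\mathcal{G}_f(y)<d$. Then
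\[
\mathcal{G}_g(h(x))=d^n\,\mathcal{G}_g(h(y))\le C\,\mathcal{G}_f(x).
\]
So $h$ has polynomial growth, and hence it is a polynomial map. The same
argument applies to $h^{-1}$.
\end{proof}

\end{document}
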